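\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Pin}{Pin}
\DeclareMathOperator{\Diff}{Diff}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\psc}{\mathcal{R}^+}

\title{A Vanishing Theorem for the Index Difference in Dimension Four with Applications to Positive Scalar Curvature on Manifolds with Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

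\begin{document}
\maketitle

\begin{abstract}
We prove that Hitchin's index difference vanishes for every compact family of positive scalar curvature metrics on $S^4$, and more generally on any closed spin $4$-manifold with $b_2=0$. This is the opposite of what happens in dimensions at least six. We deduce that the space of positive scalar curvature metrics on the disc $D^5$ which are collared at the boundary is not weakly contractible, although relative higher index theory is trivial for the disc. We also find spin $5$-manifolds with infinitely many such metrics which agree near the boundary and are concordant, but which are not isotopic even if the boundary metric is allowed to vary.
\end{abstract}

\section{Introduction}
Most of what is known about the space $\psc(N)$ of positive scalar curvature metrics on a closed spin manifold of high dimension $n$ comes from the Dirac operator. This operator is invertible for every metric in $\psc(N)$, and the space of all metrics is contractible. Hitchin \cite{Hit} used these two facts to define the index difference
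$$\pi_k(\psc(N))\rightarrow KO_{n+k+1}.$$
For $n\geq 6$, Botvinnik, Ebert and Randal-Williams \cite{BERW} showed that it is nonzero whenever its target is nonzero and $\psc(N)$ is nonempty. See also \cite{CSS}, and the preprint \cite{Per} for $n=5$. In contrast, $\psc(S^3)$ is contractible by the work of Bamler and Kleiner \cite{BK}. These results leave open what happens on $S^4$.

Now let $M$ be a compact spin manifold with boundary $N$. We denote by $\psc(M)$ the space of positive scalar curvature metrics which are collared at the boundary, with no restriction on the boundary metric. Chang, Weinberger and Yu \cite{CWY} defined a relative index which obstructs the existence of such metrics. With a view to their classification, Seyedhosseini \cite{Sey} introduced a relative index difference and a relative rho-invariant. These give classes in the first two groups of the exact sequence
$$K_{*+1}(C^*(\Gamma,\Lambda))\rightarrow S_*^{\Gamma,\Lambda}(M,N)\rightarrow K_*(M,N),$$
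where $\Gamma=\pi_1(M)$ and $\Lambda=\pi_1(N)$, and the rho-invariant lifts the fundamental class. If $\Lambda\rightarrow\Gamma$ is an isomorphism, the first group is zero and neither class distinguishes any two metrics. The basic test of this approach to classification is therefore the disc. Is $\psc(D^n)$ contractible? This is also a version for families of the question whether concordance implies isotopy on $S^{n-1}$.

In this paper we determine the index difference on $S^4$ and answer the question about the disc for $n=5$. Our first result is Theorem \ref{thm:vanishing}. It implies that on a closed spin $4$-manifold $N$ with $b_2(N)=0$, the index difference of any family of positive scalar curvature metrics over a finite complex is zero. In particular,
$$\pi_k(\psc(S^4))\rightarrow KO_{k+5}\quad\text{is zero for all }k.$$
This is an integral statement, so it includes the degrees in which the target is $\Z/2$. It follows that no homotopy sphere with nonzero $\alpha$-invariant comes from a family of diffeomorphisms of $D^4$.

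Relative index theory discards all information which could be changed by moving the boundary metric. The vanishing theorem shows that in dimension five it discards too much. We prove in Theorem \ref{thm:disc} that
$$\psc(D^5)\quad\text{is not weakly contractible.}$$
For other $5$-manifolds the phenomenon is visible on path components. Theorem \ref{thm:components} applies, for instance, to the product of $D^2$ with a punctured lens space of odd prime order. It gives infinitely many concordant metrics, all equal near the boundary, which lie in different path components of $\psc(M)$.

The proofs use the Seiberg--Witten equations \cite{Wit} and the finite-dimensional approximation of Bauer and Furuta \cite{BF}. The closest earlier work known to us is that of Baraglia \cite{Bar}, who used this approximation to constrain the index bundle of a closed family of $4$-manifolds. Our theorem is a secondary version of such a constraint, and it determines the whole class in quaternionic $K$-theory. A related independence of the metric on homology $S^1\times S^3$'s follows from \cite{MRS}. Ruberman \cite{Rub} used gauge theory to find concordant metrics which are not isotopic on $4$-manifolds with $b_2^+>0$; see also \cite{Kon}. Our examples do not arise by placing such metrics on the boundary, since they all have the same boundary metric. We construct them from lens spaces, following Botvinnik and Gilkey \cite{BG}.

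The method is tied to dimension four, and it falls short of a classification. We do not decide whether $\psc(S^4)$ is contractible, or whether $\psc(D^n)$ is contractible for any $n\geq 6$.

The second section fixes our conventions on family indices. The third section contains the proof of the vanishing theorem. In the fourth section we turn it into an obstruction to isotopy on $5$-manifolds with cylindrical ends, and in the last section we give the applications.

\section{Families of Dirac Operators on Four-Manifolds}\label{sec:families}
Let $N$ be a closed connected spin $4$-manifold and $L$ a flat Hermitian line bundle on $N$. Let a finite group $G$ act on $N$, on its spin structure and on $L$, preserving the flat connection. The reader interested only in the index difference on $S^4$ may take $G$ and $L$ to be trivial.

Fix an invariant metric $h_*$ and denote by $S^\pm$ its complex half-spinor bundles tensored with $L$. For any metric $h$ there is a unique positive $h_*$-symmetric endomorphism of $TN$ which takes $h_*$-orthonormal frames to $h$-orthonormal frames. It lifts to the spin structures and identifies the twisted half-spinor bundles of $h$ with $S^\pm$, see \cite{BoG}. The Dirac operators thus form a norm continuous, equivariant family
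$$D_h\colon H^+\rightarrow H^-,\qquad H^+=W^{3,2}(S^+),\quad H^-=W^{2,2}(S^-).$$
We define the Sobolev norms using the connection Laplacian of $h_*$. If $\scal_h>0$, then $D_h$ is invertible by the Schr\"odinger--Lichnerowicz formula.

If $L$ is trivial with trivial $G$-action, then $S^\pm$ carry a quaternionic structure $\mathbf j$. It is antilinear and commutes with $G$, with $D_h$ and with Clifford multiplication by real forms. We treat two cases at once:
\begin{itemize}
\item $\F=\C$, $K_\F=K$ and $\Pi=S^1$, for arbitrary $L$;
\item $\F=\HH$, $K_\F=KSp$ and $\Pi=\Pin(2)=S^1\cup \mathbf jS^1$, for trivial $L$.
\end{itemize}

Let $U_i\subset H^-$ be the sum of the first $i$ eigenspaces of the connection Laplacian and $\pi_i$ the orthogonal projection onto it. The spaces $U_i$ consist of smooth sections and are invariant under $G$ and $\F$. The projections $\pi_i$ converge strongly to the identity.

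\begin{definition}\label{def:index}
Let $(P,P_0)$ be a pair of finite free $G$-CW-complexes. Let $(h_p)_{p\in P}$ be a continuous equivariant family of metrics on $N$ with $\scal_{h_p}>0$ for $p\in P_0$, and write $D_p=D_{h_p}$. For large $i$ we have $U_i+D_p(H^+)=H^-$ for all $p$, so the spaces $V_p=D_p^{-1}(U_i)$ form a $G$-vector bundle $V$ over $P$. Over $P_0$ the map $D\colon V\rightarrow P\times U_i$ is an isomorphism. The \textit{index} of the family is the class
$$\ind(D)=[V,\,P\times U_i,\,D]\in K_\F(P/G,P_0/G).$$
It does not depend on $i$.
\end{definition}

\begin{remark}\label{rem:inddiff}
Take $G$ and $L$ trivial. Given $h_0\in\psc(N)$ and a map $u$ from a finite complex $B$ to $\psc(N)$, consider the family $(1-t)h_0+tu(b)$ over $(B\times[0,1],B\times\{0,1\})$. Its index lies in $KSp^{-1}(B)\cong KO^{-5}(B)$. Under the Morita equivalence between $\mathrm{Cl}_4$ and $\HH$, this class is Hitchin's index difference of $u$ (see \cite{Hit} and \cite[II.7 and III.16]{LM}).
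\end{remark}

\section{The Vanishing Theorem}
In this section we assume that the second Betti number $b_2(N)$ is zero. The signature of $N$ then vanishes, so each $D_h$ has Fredholm index zero.

\subsection{A Nonlinear Dirac Equation}
The assumption on $b_2$ allows us to eliminate the connection from the Seiberg--Witten equations.

\begin{lemma}
For each metric $h$, the operator $d^+_h$ is an isomorphism from the $h_*$-coexact real $1$-forms of class $W^{4,2}$ to the $h$-self-dual $2$-forms of class $W^{3,2}$.
\end{lemma}
\begin{proof}
If $d_h^+a=0$, then $0=\int da\wedge da=-\|da\|^2$. A form which is closed and coexact is zero, so the operator is injective. The coexact forms are a complement to the closed ones. Hence the cokernel is that of $d_h^+$ on all $1$-forms. This is the space of self-dual harmonic forms, which is zero.
\end{proof}

Let $c$ denote Clifford multiplication for $h$. The map $\omega\mapsto c(\sqrt{-1}\,\omega)$ identifies real self-dual $2$-forms with traceless Hermitian endomorphisms of $S^+$. Since $W^{3,2}$ is an algebra in dimension four, we can make the following
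\begin{definition}
For $\varphi\in H^+$ let $a_h(\varphi)$ be the $h_*$-coexact $1$-form with
$$c\big(\sqrt{-1}\,d_h^+a_h(\varphi)\big)=\varphi\varphi^*-\tfrac12|\varphi|^2.$$
Set $C_h(\varphi)=c\big(\sqrt{-1}\,a_h(\varphi)\big)\varphi\in H^-$.
\end{definition}

The map $(h,\varphi)\mapsto C_h(\varphi)$ is continuous, $G$-equivariant and cubic in $\varphi$. If $h$ ranges over a compact set and $\varphi$ over a bounded set, then $C_h(\varphi)$ is bounded in $W^{3,2}$. It therefore ranges over a relatively compact subset of $H^-$.

The map $C_h$ clearly commutes with $S^1$. In the quaternionic case $\mathbf j\varphi$ is pointwise orthogonal to $\varphi$ and has the same length. Since $S^+$ has rank two, this gives $a_h(\mathbf j\varphi)=-a_h(\varphi)$, and so $C_h(\mathbf j\varphi)=\mathbf jC_h(\varphi)$. Thus $C_h$ is $\Pi$-equivariant in both cases.

\begin{lemma}\label{lem:estimates}
\begin{enumerate}
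\item Given a compact set of metrics, there is $R>0$ such that for each $h$ in this set, all solutions of $D_h\varphi+C_h(\varphi)=0$ satisfy $\|\varphi\|_{H^+}<R$.
\item If $\scal_h>0$ and $t\in[0,1]$, the only solution of $D_h\varphi+tC_h(\varphi)=0$ is zero.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $D_h\varphi+C_h(\varphi)=0$ and $a=a_h(\varphi)$. Then $\varphi$ is in the kernel of the Dirac operator of the connection $\nabla_a=\nabla+\sqrt{-1}\,a$. By elliptic regularity $\varphi$ and $a$ are smooth. Since $L$ is flat, the Weitzenb\"ock formula reads
$$0=\nabla_a^*\nabla_a\varphi+\tfrac14\scal_h\varphi+c\big(\sqrt{-1}\,d^+_ha\big)\varphi
=\nabla_a^*\nabla_a\varphi+\tfrac14\scal_h\varphi+\tfrac12|\varphi|^2\varphi.$$
At a maximum of $|\varphi|$ we have $\mathrm{Re}\langle\nabla_a^*\nabla_a\varphi,\varphi\rangle\geq0$. Hence
\begin{equation}\label{eq:sup}
\sup|\varphi|^2\leq\max\big(0,-\tfrac12\min\scal_h\big).
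\end{equation}
This proves the second claim for $t>0$, because $\sqrt t\,\varphi$ then solves the equation with $t=1$. For $t=0$ the claim is the invertibility of $D_h$.

For the first claim fix $q>4$. The operator $d_h^+\oplus d^*_{h_*}$ is elliptic, so \eqref{eq:sup} bounds $a$ in $W^{1,q}\subset C^0$. The Dirac equation then bounds $\varphi$ in $W^{1,q}$. Since $W^{k,q}$ is an algebra for $k\geq 1$, two more rounds of this argument bound $\varphi$ in $W^{3,q}$. All constants are uniform on compact sets of metrics.
\end{proof}

We return to the family of Definition \ref{def:index}. Write $C_p=C_{h_p}$, choose $R$ for this family as in Lemma \ref{lem:estimates}, and put
$$Q=(P\times\{1\})\cup(P_0\times[0,1]).$$

\begin{proposition}\label{prop:approx}
For sufficiently large $i$, the vector
$$f(p,t,\varphi)=D_p\varphi+t\,\pi_iC_p(\varphi)\in U_i$$
is nonzero for all $(p,t)\in Q$ and all $\varphi\in D_p^{-1}(U_i)$ with $\|\varphi\|_{H^+}=R$.
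\end{proposition}
\begin{proof}
Otherwise there are zeros $(p_i,t_i,\varphi_i)$ for infinitely many $i$. After passing to a subsequence, $(p_i,t_i)$ converges to some $(p,t)\in Q$ and $C_{p_i}(\varphi_i)$ converges in $H^-$. Then $\pi_iC_{p_i}(\varphi_i)$ has the same limit. Hence $D_{p_i}\varphi_i$ converges, and so does $D_p\varphi_i$. By the elliptic estimate and Rellich's lemma, a subsequence of the $\varphi_i$ converges in $H^+$. Its limit $\varphi$ has norm $R$ and satisfies $D_p\varphi+tC_p(\varphi)=0$. This contradicts Lemma \ref{lem:estimates}.
\end{proof}

\subsection{Equivariant Maps of Sphere Bundles}
The next lemma recovers linear information from the nonlinear map $f$.

\begin{lemma}\label{lem:projective}
Let $E$ be an $\F$-vector bundle of rank $r$ over a finite complex $B$. If there is a $\Pi$-equivariant map $S(E)\rightarrow S(\F^r)$, then $[E]=[\F^r]$ in $K_\F(B)$.
\end{lemma}
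\begin{proof}
Let $(\mathcal H^*,d)$ be $(K^*,2)$ if $\F=\C$ and $(KO^*,4)$ if $\F=\HH$, so that $K_\F=\mathcal H^d$. Let $\xi$ be the tautological line bundle on the projective bundle $\mathbb P(E)$ and put $x=[\xi]-[\F]\in\mathcal H^d(\mathbb P(E))$. By the projective bundle theorem \cite{CF}, $\mathcal H^*(\mathbb P(E))$ is a free $\mathcal H^*(B)$-module with basis $1,x,\dots,x^{r-1}$, and
$$x^r=c_1x^{r-1}-c_2x^{r-2}+\cdots,\qquad c_1=[E]-[\F^r].$$
It thus suffices to prove that $x^r=0$.

Consider the projection $\tau\colon S(E)/\Pi\rightarrow\mathbb P(E)$. The bundle $\tau^*\xi$ is associated to the principal $\Pi$-bundle $S(E)$. The given equivariant map therefore identifies it with the pullback of the tautological bundle along
$$S(E)/\Pi\rightarrow S(\F^r)/\Pi\rightarrow\mathbb P(\F^r).$$
The space $\mathbb P(\F^r)$ is covered by $r$ contractible open sets, so the $r$-th power of its class $x$ vanishes. Hence $\tau^*(x^r)=0$.

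If $\F=\C$, then $\tau$ is the identity. If $\F=\HH$, then $\tau$ is a fibre bundle with compact structure group and fibre $\mathrm{Sp}(1)/\Pin(2)=\R P^2$. This fibre has Euler characteristic one, so $\tau^*$ is injective in every cohomology theory by the theorem of Becker and Gottlieb \cite{BeG}. In both cases $x^r=0$.
\end{proof}

\begin{theorem}\label{thm:vanishing}
Let $b_2(N)=0$. For every family as in Definition \ref{def:index},
$$\ind(D)=0\quad\text{in }K_\F(P/G,P_0/G).$$
\end{theorem}
\begin{proof}
Put $Q_0=P_0\times\{0\}$. The projection $(Q,Q_0)\rightarrow(P,P_0)$ is an equivariant homotopy equivalence of pairs, so we may compute the index over $Q$. Choose $i$ as in Proposition \ref{prop:approx}. Let $V'$ and $U'$ be the bundles over $Q/G$ defined by $V$ and $U_i$. They have the same rank, since $D_p$ has index zero.

Extend $f$ from the sphere of radius $R$ so that it is positively homogeneous of degree one. This gives a fibre-preserving $\Pi$-map $f\colon V'\rightarrow U'$ which vanishes only on the zero section. Over $Q_0/G$ it is the linear isomorphism $D$.

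Choose a bundle $U''$ and a trivialisation of $U'\oplus U''$, with fibre $\F^r$. We obtain a $\Pi$-map
$$f\oplus\mathrm{id}\colon V'\oplus U''\rightarrow\F^r$$
which vanishes only on the zero section and is a linear trivialisation over $Q_0/G$. Using this trivialisation, $V'\oplus U''$ descends to a bundle $E$ on the complex obtained from $Q/G$ by collapsing $Q_0/G$, and $\ind(D)=[E]-[\F^r]$. The map $f\oplus\mathrm{id}$ descends as well. After normalisation it is a $\Pi$-map $S(E)\rightarrow S(\F^r)$, and Lemma \ref{lem:projective} applies.
\end{proof}

Together with Remark \ref{rem:inddiff} this gives
\begin{corollary}\label{cor:sphere}
Let $N$ be a closed connected spin $4$-manifold with $b_2(N)=0$. The index difference of any map from a finite complex to $\psc(N)$ is zero. In particular, $\pi_k(\psc(S^4))\rightarrow KO_{k+5}$ is zero for all $k\geq 0$.
\end{corollary}

An element of $\pi_k(\Diff_\partial(D^4))$ determines a diffeomorphism of $D^{k+4}$ relative to the boundary, and hence a homotopy sphere of dimension $k+5$. It also determines an element of $\pi_k(\psc(S^4))$, by pulling back the round metric. Up to sign, the index difference of the latter is the $\alpha$-invariant of the former (\cite{Hit}, see also \cite{CSS}). We conclude
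\begin{corollary}
Every homotopy sphere which arises from $\pi_*(\Diff_\partial(D^4))$ has vanishing $\alpha$-invariant.
\end{corollary}
The corresponding statement for $D^6$ is false by \cite{CSS}.

\section{Isotopies on Manifolds with Cylindrical Ends}
Let $M$ be a compact connected spin $5$-manifold with connected boundary $N$, and put $M_\infty=M\cup_N(N\times[0,\infty))$.

\begin{definition}
The space $\psc(M)$ consists of the positive scalar curvature metrics on $M_\infty$ which have the form $dr^2+h$ on $N\times[r_0,\infty)$ for some $r_0$ and some $h$. It carries the direct limit over $r_0$ of the $C^\infty$-topologies. An \textit{isotopy} is a path in $\psc(M)$.

As in \cite{Sey}, two metrics $g_0,g_1\in\psc(M)$ are \textit{concordant} if there is a positive scalar curvature metric on $M_\infty\times\R$ which equals $g_0+ds^2$ for $s\ll0$, equals $g_1+ds^2$ for $s\gg0$, and is a product in the $r$-direction for $r\gg0$.
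\end{definition}

This is one of the usual models for the space of collared metrics on $M$. A compact family in $\psc(M)$ has a common $r_0$. We will therefore enlarge $M$ inside $M_\infty$, without further comment, until the metrics under consideration are products near and beyond its boundary.

Let a finite group $G$ act on $M$ and on its spin structure, and let $L$ be an equivariant flat Hermitian line bundle on $M$. Let $g_0,g_1\in\psc(M)$ be invariant metrics with the same boundary metric $h_0$.

\begin{definition}
A \textit{positive cobordism} from $g_0$ to $g_1$ is a compact spin $G$-manifold $X$ of dimension six with corners. It carries an invariant positive scalar curvature metric, which is a product near each face. Its faces are $(M,g_0)$, $(M,g_1)$, a side face $(N\times[0,\ell],h_0+ds^2)$ and a closed manifold $Y$, called the \textit{extra boundary}. We also require an extension of $L$ to an equivariant flat bundle on $X$, which on the side face is pulled back from $N$.
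\end{definition}

Glue the two ends of $M\times[0,1]$ to the two copies of $M$ in $X$. The result has boundary $Y\sqcup(N\times S^1)$. After multiplying one of the two identifications of spin structures by $-1$ if necessary, its spin structure extends over $N\times D^2$. We obtain a spin $G$-manifold
$$Z=X\cup(M\times[0,1])\cup(N\times D^2)\cup(Y\times[0,\infty)),$$
and $L$ extends over it. Give $Z$ an invariant metric which is the product metric on $Y\times[0,\infty)$. The twisted Dirac operator of $Z$ is Fredholm, because the end has positive scalar curvature. We denote its equivariant $L^2$-index by
$$\ind_G(X,L)\in R(G).$$
It does not depend on the metric on the compact part of $Z$.

\begin{proposition}\label{prop:obstruction}
Suppose $b_2(N)=0$, and let $X$ be a positive cobordism from $g_0$ to $g_1$. Let $B$ be a closed manifold with a free $G$-action. Suppose there is an equivariant map $B\times[0,1]\rightarrow\psc(M)$ which is constant equal to $g_0$ on $B\times\{0\}$ and to $g_1$ on $B\times\{1\}$. Then $\ind_G(X,L)$ maps to zero under $R(G)\rightarrow K_G(B)=K(B/G)$.
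\end{proposition}

\begin{proof}
The plan is to put a family of metrics on $Z$, parametrised by $B$, whose Dirac operators become invertible after a relatively compact perturbation. We may assume that the given family $g_{b,t}$ is smooth and is constant for $t$ near $0$ and $1$. Denote its boundary metrics by $h_{b,t}$.

\medskip\noindent\textit{A perturbation on the boundary.} Choose a smooth function $\beta\colon[0,1]\rightarrow[0,1]$ which is $1$ near $0$ and $0$ near $1$. For $z=(t,s)\in[0,1]^2$ set
$$h_{b,z}=\beta(s)h_{b,t}+(1-\beta(s))h_0.$$
There is $\delta>0$ such that $h_{b,z}$ has positive scalar curvature whenever $z$ is within distance $3\delta$ of the boundary of the square. Let $P=B\times[0,1]^2$ and let $P_0$ be the subset just described.

By Theorem \ref{thm:vanishing} with $\F=\C$, the class $[V,P\times U_i,D]$ is zero. Choose $i$ so large that the rank of $U_i$ exceeds $\dim P$. We are then in the stable range, so the isomorphism $D$ over $P_0$ extends to an equivariant isomorphism $\Theta\colon V\rightarrow P\times U_i$. We may take $\Theta$ to be smooth and equal to $D$ when $z$ is within distance $2\delta$ of the boundary.

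Let $\mathrm{pr}_p$ be the $L^2$-orthogonal projection onto $V_p$, and put
$$K_p=(\Theta_p-D_p)\,\mathrm{pr}_p.$$
This is a smooth equivariant family of smoothing operators. The operator $D_p+K_p$ maps $V_p$ isomorphically onto $U_i$. It induces the same isomorphism $H^+/V_p\rightarrow H^-/U_i$ as $D_p$. Hence $D_p+K_p$ is invertible for every $p\in P$.

\medskip\noindent\textit{A family of metrics on $Z$.} Fix a large number $T$. Keep the given metrics on $X$ and on $Y\times[0,\infty)$. Replace $M\times[0,1]$ by $M\times[0,T]$ with the metric $g_{b,t/T}+dt^2$. The circle in $N\times S^1$ now has length $T+\ell$.

Give $D^2$ a metric of nonnegative curvature whose boundary collar is a flat cylinder of circumference $T+\ell$ and length $T$. This collar contains a square $[0,T]^2$ whose side $s=0$ is the $t$-interval on the boundary. On $N\times D^2$ use the sum of this metric and a metric on $N$. We take the latter to be $h_{b,z/T}$ over a point $z$ of the square, and $h_0$ elsewhere.

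These metrics fit together smoothly and depend equivariantly on $b$. Their derivatives in the directions $t$ and $s$ are $O(1/T)$. So there is $\kappa>0$ such that, for all large $T$ and all $b$, the scalar curvature is at least $4\kappa^2$ outside $N\times(3\delta T,(1-3\delta)T)^2$. Let $\mathcal D_b$ be the twisted Dirac operator on $Z$.

\medskip\noindent\textit{An estimate over the square.} We identify the spinors on $N\times[0,T]^2$ with sections of $(S^+\oplus S^-)\otimes\C^2$ as in Section \ref{sec:families}. We also multiply them by the square root of the volume density, so that the $L^2$-inner product on $N$ does not depend on $z$. Let $\mathbf D_p$ and $\mathbf K_p$ be the odd self-adjoint operators corresponding to $D_p$ and $K_p$, and let $\varepsilon$ be the grading of $S^+\oplus S^-$. Then
$$\mathcal D_b=\mathbf D_{b,z/T}\otimes1+\varepsilon\otimes D_{\R^2}+O(1/T),$$
where $D_{\R^2}$ is the flat Dirac operator and the last term is a bundle endomorphism.

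Let $\mathcal K_b=\mathbf K_{b,z/T}\otimes1$, extended by zero to $Z$, and let $A=\mathbf D_{b,z/T}+\mathbf K_{b,z/T}$. By invertibility and the compactness of $P$, there is $\kappa'>0$, independent of $b$, $z$ and $T$, with
$$\|Av\|_{L^2(N)}\geq\kappa'\|v\|_{W^{1,2}(N)}.$$
Since $A$ anticommutes with $\varepsilon$, the anticommutator of $A\otimes1$ and $\varepsilon\otimes D_{\R^2}$ involves only the $z$-derivatives of $A$. These have norm $O(1/T)$ as operators from $W^{1,2}(N)$ to $L^2(N)$. Expanding the square of the norm, we find for large $T$ that
\begin{equation}\label{eq:square}
\|(\mathcal D_b+\mathcal K_b)u\|\geq\tfrac12\kappa'\|u\|
\end{equation}
for all $u$ with compact support in $N\times(0,T)^2$.

\medskip\noindent\textit{The global estimate.} Choose functions $\chi_1,\chi_2$ on $Z$ with $\chi_1^2+\chi_2^2=1$ and gradients of size $O(1/T)$. We require $\chi_1$ to be a function of $z$ with compact support in $(0,T)^2$ which equals $1$ on $[2\delta T,(1-2\delta)T]^2$. Both functions commute with $\mathcal K_b$. On the support of $\chi_2$, the operator $\mathcal K_b$ vanishes and the scalar curvature is at least $4\kappa^2$.

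We apply \eqref{eq:square} to $\chi_1u$ and the Schr\"odinger--Lichnerowicz formula to $\chi_2u$. This gives
\begin{align*}
\|(\mathcal D_b+\mathcal K_b)u\|^2&\geq\tfrac12\sum_{k=1,2}\|(\mathcal D_b+\mathcal K_b)\chi_ku\|^2-O(T^{-2})\|u\|^2\\
&\geq\Big(\tfrac12\min\big(\kappa,\tfrac12\kappa'\big)^2-O(T^{-2})\Big)\|u\|^2.
\end{align*}
Thus, for large $T$, the odd self-adjoint operators $\mathcal D_b+\mathcal K_b$ are invertible for all $b$.

The operator $\mathcal K_b$ is bounded and compactly supported, so it is compact relative to $\mathcal D_b$. It follows that the family $(\mathcal D_b)$ has index zero in $K_G(B)$. Finally, deform the metrics linearly to a single invariant metric, without changing them on the end. This is a homotopy of equivariant Fredholm families. It shows that the index of $(\mathcal D_b)$ is the image of $\ind_G(X,L)$.
\end{proof}

\section{Applications to the Classification of Positive Scalar Curvature Metrics}

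\subsection{Positive Cobordisms from Lens Spaces}
Fix an odd prime $p$. Let $\Z/p$ act on $S^5\subset\C^3$ by scalar multiplication, and let $Y_0$ be the quotient with its round metric. An action of a group of odd order on a spin manifold lifts uniquely to the spin structure, and we always use this lift.

For $0\neq k\in\Z/p$ let $\eta_k$ be one half of the equivariant eta invariant of the Dirac operator of $S^5$ at $k$. The equivariant Atiyah--Patodi--Singer theorem \cite{APS,Don} says that the character of the index at $k$ is the usual fixed point contribution minus the corresponding term of the boundary. Apply it to $D^6$ with an invariant collared metric of positive scalar curvature. The index is zero and the origin is the only fixed point, so
\begin{equation}\label{eq:eta}
|\eta_k|=|2\sin(\pi k/p)|^{-3}\neq0.
\end{equation}

The following construction is the one used in \cite{BG}, carried out relative to a boundary. The group $\Omega_5^{\mathrm{spin}}(B\Z/p)$ is finite, and we let $m$ be its order.

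\begin{lemma}\label{lem:surgery}
Let $W$ be a compact connected spin $5$-manifold with boundary, and let $g$ be any positive scalar curvature metric on $W$. Let $\gamma\in\pi_1(W)$ have order $p$, and use it to map $Y_0$ to $B\pi_1(W)$. For each $j\geq1$ there are
\begin{itemize}
\item a positive scalar curvature metric $g'$ on $W$ which equals $g$ near $\partial W$, and
\item a spin cobordism over $B\pi_1(W)$, relative to $\partial W$, from $W\sqcup jm\,Y_0$ to $W$.
\end{itemize}
The cobordism carries a positive scalar curvature metric. This metric is a product near both ends, where it restricts to the given metrics and to $g'$ respectively. It equals $g+ds^2$ near the side face.
\end{lemma}
\begin{proof}
Start with the disjoint union of $W\times[0,1]$ and a spin nullbordism of $jm\,Y_0$ over $B\pi_1(W)$. By surgery on spheres of dimension at most two in the interior, we make it connected, with fundamental group $\pi_1(W)$ and with $\pi_2=0$. The inclusion of the outgoing copy of $W$ is then $2$-connected.

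The cobordism has dimension six, so by \cite{Wall} it can be built from the outgoing end using only handles of index at least three. Seen from the incoming end, it is the trace of surgeries of codimension at least three, performed away from $\partial W$. The surgery theorem of Gromov and Lawson \cite{GL}, in the form for traces due to Gajer \cite{Gaj}, provides the metrics.
\end{proof}

\subsection{The Five-Dimensional Disc}
Although the disc is simply connected, it has symmetries. We use them to turn the eta invariants of lens spaces into families of metrics.

\begin{theorem}\label{thm:disc}
The space $\psc(D^5)$ is not weakly contractible.
\end{theorem}
\begin{proof}
Let $G=\Z/p$ act on $D^5\subset\C^2\oplus\R$ by scalar multiplication on $\C^2$, and let $L$ be trivial. Let $g_0\in\psc(D^5)$ be a rotationally symmetric metric, for instance a torpedo metric.

Choose an invariant tubular neighbourhood $S^3\times D^2$ of a round sphere $S^3\subset\C^2\oplus0$, lying in the interior of the disc and missing the fixed axis. Its quotient $W$ has fundamental group $G$. Apply Lemma \ref{lem:surgery} to $W$ with $j=1$, and pass to the $G$-coverings. Extend the metric by $g_0$, and the cobordism by a product, over the rest of the disc. We obtain an invariant metric $g_1\in\psc(D^5)$ and a positive cobordism $X$ from $g_0$ to $g_1$. Its extra boundary consists of $m$ copies of $S^5$ with the free linear action.

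The associated manifold $Z$ is obtained from
$$(D^5\times S^1)\cup(S^4\times D^2)=S^6,$$
with a linear action, by a modification away from the fixed point set. The fixed point contributions for $Z$ and $S^6$ therefore agree. Those for $S^6$ vanish, since the round metric is invariant and has positive scalar curvature. Hence the character of $\ind_G(X,L)$ at $k\neq0$ is $\pm m\eta_k$. By \eqref{eq:eta}, we have $\ind_G(X,L)\neq0$.

Let $I\subset R(G)$ be the augmentation ideal and let $B=S^{2n-1}$, with the free action by scalars. The kernel of $R(G)\rightarrow K(B/G)$ is $I^n$, see \cite{At}. Evaluating characters at a generator embeds $I$ in $\Z[\zeta]$, where $\zeta=e^{2\pi\sqrt{-1}/p}$, and takes $I^n$ into the ideal $(1-\zeta)^n$. Thus $\bigcap_nI^n=0$. We can therefore choose $n$ such that $\ind_G(X,L)$ has nonzero image in $K(B/G)$.

Suppose $\psc(D^5)$ were weakly contractible. Since $G$ acts freely on $B$, the map $B\times\{0,1\}\rightarrow\psc(D^5)$ given by $g_0$ and $g_1$ would extend equivariantly over $B\times[0,1]$, one orbit of cells at a time. As $b_2(S^4)=0$, this contradicts Proposition \ref{prop:obstruction}.
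\end{proof}

\subsection{Concordance and Isotopy}
In the presence of torsion in the fundamental group we can use a flat line bundle instead of a family.

\begin{theorem}\label{thm:components}
Let $M$ be a compact connected spin $5$-manifold whose boundary $N$ is connected and has $b_2(N)=0$. Suppose that $\pi_1(N)$ contains an element $\gamma$ of odd prime order with nonzero image in $H_1(M;\Z)$. For every $g_0\in\psc(M)$ there are metrics $g_1,g_2,\ldots\in\psc(M)$ with the following properties:
\begin{enumerate}
\item each $g_j$ equals $g_0$ outside a compact subset of $M_\infty$;
\item each $g_j$ is concordant to $g_0$;
\item the metrics $g_0,g_1,g_2,\dots$ lie in pairwise different path components of $\psc(M)$.
\end{enumerate}
\end{theorem}
\begin{proof}
We may assume that $g_0=dr^2+h_0$ on $N\times[0,\infty)$. Let $p$ be the order of $\gamma$. Applying Lemma \ref{lem:surgery} to $W=N\times[1,2]$ gives metrics $k_j$ on $W$. Define $g_j$ to be $k_j$ on $W$ and $g_0$ elsewhere, so that the first claim holds. After extension by a product, the cobordisms of the lemma become positive cobordisms $X_j$ from $g_0$ to $g_j$, with extra boundary $jm\,Y_0$. Every flat line bundle on $M$ extends over them. Let $X_0$ be the product cobordism.

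We construct the concordance by bending the strip which carries $k_j$ into the cylindrical end. In the $(r,s)$-plane choose a smooth convex curve which comes down along the line $r=1$ and leaves along the line $s=0$ in the direction of increasing $r$. By rescaling the bend, we can make its curvature $\lambda$ as small as we like. Let $v$ be arclength, and let $u\in[0,1]$ be the distance from the curve on its inner side. On this strip the metric $g_0+ds^2$ equals
$$(h_0+du^2)+(1-\lambda(v)u)^2dv^2.$$
Replace $h_0+du^2$ by $k_j$, using $u=r-1$ as the coordinate on $W$. The two agree near $u=0$ and $u=1$, so the result is a smooth metric on $M_\infty\times\R$. On the strip its scalar curvature is
$$\scal_{k_j}+\frac{2\lambda\,\mathrm{div}_{k_j}\mathrm{grad}_{k_j}u}{1-\lambda u},$$
which is positive if $\lambda$ is small. The new metric equals $g_0+ds^2$ for $s\ll0$ and $g_j+ds^2$ for $s\gg0$. For large $r$ it is a product in the $r$-direction. This proves the second claim.

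For the third claim choose a character $\chi\colon\pi_1(M)\rightarrow S^1$ with $\chi(\gamma)\neq1$. Up to a sign convention for the exponent $a$, the rho-invariant of $Y_0$ for the character $\chi^a$ is
$$\rho_a=\frac1p\sum_{k\neq0}\big(\chi(\gamma)^{ak}-1\big)\eta_k.$$
The numbers $\rho_a$ are the Fourier coefficients of the function on $\Z/p$ which equals $\eta_k$ at $k\neq0$ and $-\sum_{k\neq0}\eta_k$ at $0$. By \eqref{eq:eta} this function is not zero, so $\rho_a\neq0$ for some $a$. Let $L$ be the flat line bundle of $\chi^a$.

Suppose that $g_i$ and $g_j$ are isotopic. Glue the reverse of $X_i$ to $X_j$ to obtain a positive cobordism $X$ from $g_i$ to $g_j$. Apply Proposition \ref{prop:obstruction} with $G$ trivial and $B$ a point, once to $L$ and once to the trivial line bundle. It gives $\ind(X,L)=\ind(X,\C)=0$. On the other hand, the local terms in the Atiyah--Patodi--Singer formula are the same for these two flat bundles. Hence
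$$0=\ind(X,L)-\ind(X,\C)=\pm(j-i)m\rho_a,$$
and so $i=j$.
\end{proof}

\begin{corollary}
Let $M$ be the product of $D^2$ with a three-dimensional lens space of odd prime order from which an open ball has been removed, with the corners rounded. Then $\psc(M)$ has infinitely many path components within a single concordance class. All metrics in $\psc(M)$ have the same relative rho-invariant in $S_*^{\Gamma,\Lambda}(M,N)$, and their index differences in $K_*(C^*(\Gamma,\Lambda))$ vanish.
\end{corollary}
\begin{proof}
The manifold $M$ is parallelisable and has a handle decomposition with handles of index at most two. Hence $\psc(M)$ is nonempty by \cite{GL,Gaj}. The dual handles have index at least three, so $N$ is connected and $\pi_1(N)\rightarrow\pi_1(M)\cong\Z/p$ is an isomorphism. Since $M$ is rationally acyclic, Lefschetz duality gives $b_2(N)=0$. Thus Theorem \ref{thm:components} applies.

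The relative group $C^*$-algebra is a suspension of the mapping cone of an isomorphism, so its $K$-theory is zero. This gives the vanishing of the index differences. It also shows that $S_*^{\Gamma,\Lambda}(M,N)\rightarrow K_*(M,N)$ is injective. Every relative rho-invariant maps to the fundamental class, so they all coincide.
\end{proof}

\begin{thebibliography}{99}
\bibitem{At} M.~F.~Atiyah, \emph{$K$-theory}, Benjamin, New York, 1967.
\bibitem{APS} M.~F.~Atiyah, V.~K.~Patodi and I.~M.~Singer, \emph{Spectral asymmetry and Riemannian geometry I, II}, Math. Proc. Cambridge Philos. Soc. 77 and 78 (1975).
\bibitem{BK} R.~Bamler and B.~Kleiner, \emph{Ricci flow and contractibility of spaces of metrics}, arXiv:1909.08710.
\bibitem{Bar} D.~Baraglia, \emph{Constraints on families of smooth 4-manifolds from Bauer--Furuta invariants}, Algebr. Geom. Topol. 21 (2021).
\bibitem{BF} S.~Bauer and M.~Furuta, \emph{A stable cohomotopy refinement of Seiberg--Witten invariants I}, Invent. Math. 155 (2004).
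\bibitem{BeG} J.~C.~Becker and D.~H.~Gottlieb, \emph{The transfer map and fiber bundles}, Topology 14 (1975).
\bibitem{BERW} B.~Botvinnik, J.~Ebert and O.~Randal-Williams, \emph{Infinite loop spaces and positive scalar curvature}, Invent. Math. 209 (2017).
\bibitem{BG} B.~Botvinnik and P.~Gilkey, \emph{The eta invariant and metrics of positive scalar curvature}, Math. Ann. 302 (1995).
\bibitem{BoG} J.-P.~Bourguignon and P.~Gauduchon, \emph{Spineurs, op\'erateurs de Dirac et variations de m\'etriques}, Comm. Math. Phys. 144 (1992).
\bibitem{CWY} S.~Chang, S.~Weinberger and G.~Yu, \emph{Positive scalar curvature and a new index theory for noncompact manifolds}, J. Geom. Phys. 149 (2020).
\bibitem{CF} P.~E.~Conner and E.~E.~Floyd, \emph{The relation of cobordism to $K$-theories}, Lecture Notes in Math. 28, Springer, 1966.
\bibitem{CSS} D.~Crowley, T.~Schick and W.~Steimle, \emph{The Gromoll filtration, Toda brackets and positive scalar curvature}, J. Topol. 11 (2018).
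\bibitem{Don} H.~Donnelly, \emph{Eta invariants for $G$-spaces}, Indiana Univ. Math. J. 27 (1978).
\bibitem{Gaj} P.~Gajer, \emph{Riemannian metrics of positive scalar curvature on compact manifolds with boundary}, Ann. Global Anal. Geom. 5 (1987).
\bibitem{GL} M.~Gromov and H.~B.~Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980).
\bibitem{Hit} N.~Hitchin, \emph{Harmonic spinors}, Adv. Math. 14 (1974).
\bibitem{Kon} H.~Konno, \emph{Positive scalar curvature and higher-dimensional families of Seiberg--Witten equations}, J. Topol. 12 (2019).
\bibitem{LM} H.~B.~Lawson and M.-L.~Michelsohn, \emph{Spin geometry}, Princeton University Press, 1989.
\bibitem{MRS} T.~Mrowka, D.~Ruberman and N.~Saveliev, \emph{Seiberg--Witten equations, end-periodic Dirac operators, and a lift of Rohlin's invariant}, J. Differential Geom. 88 (2011).
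\bibitem{Per} N.~Perlmutter, \emph{Parametrized Morse theory and positive scalar curvature}, preprint, 2017.
\bibitem{Rub} D.~Ruberman, \emph{Positive scalar curvature, diffeomorphisms and the Seiberg--Witten invariants}, Geom. Topol. 5 (2001).
\bibitem{Sey} M.~Seyedhosseini, \emph{A variant of Roe algebras for spaces with cylindrical ends with applications in relative higher index theory}, arXiv preprint, 2020.
\bibitem{Wall} C.~T.~C.~Wall, \emph{Geometrical connectivity I}, J. London Math. Soc. 3 (1971).
\bibitem{Wit} E.~Witten, \emph{Monopoles and four-manifolds}, Math. Res. Lett. 1 (1994).
\end{thebibliography}

\end{document}
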